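\documentclass[prb,twocolumn,floatfix]{revtex4}
\usepackage{amsmath,amsfonts,amssymb}

\begin{document}

\title{Spanning trees and the universal amplitude of the Cardy-Ostlund
glass at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute exactly the super-roughening amplitude of the 2D
random-phase Sine Gordon model with piecewise parabolic wells at zero
temperature. We prove that
$\overline{(u(0)-u(r))^2}=\frac12\ln^2 r+{\cal O}(\ln r)$ for every
pinning strength, however weak, and for every short range ferromagnetic
elasticity, planar or not. The pinning strength may vary from site to
site, and the medium may be a film of any finite thickness. The
correlator of the pinning forces is shown to count spanning subgraphs
with the shape of the letter $\Theta$. At large scale this count reduces
to a $2\times2$ determinant that does not depend on the pinning. The
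value $A(T=0)=1/2$ replaces the functional RG estimates $0.29$ and
$0.88$.
\end{abstract}
\maketitle

\section{introduction}

\subsection{Overview}

A periodic elastic medium pinned by impurities in two dimensions, with
dislocations excluded, is described by the random-phase Sine Gordon, or
Cardy-Ostlund (CO), model \cite{co}. Below a temperature $T_g$ it is
expected to be super-rough \cite{toner,hwa}. For a displacement field
$u$ of period $2\pi$ this means
\begin{equation}
B(r)=\overline{\langle (u(r)-u(0))^2\rangle}=A(T)\ln^2 r+{\cal O}(\ln r),
\label{rough}
\end{equation}
with an amplitude believed to depend only on $\tau=1-T/T_g$. The
perturbative renormalization group (RG) gives
$A=2\tau^2-2\tau^3+{\cal O}(\tau^4)$ \cite{carpentier,twoloop,perret}.

Much less is known at $T=0$. Le Doussal and Schehr \cite{lds} noticed
that the free fermion results of Ref.~\cite{gll} would imply $A(0)=0$,
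and argued that the cusp of the functional RG (FRG) fixed point restores
$A(0)>0$. Two successive truncations gave them $0.88$ and $0.29$. Both
numbers depend on the cutoff function, and there is no small parameter.
Ground state computations give $0.51$ \cite{zeng}, $0.57$ \cite{rieger}
and $0.39$ \cite{schwarz}, in the normalization of
Refs.~\cite{lds,perret}. In the mathematical literature the $\ln^2$ law
itself is stated as a prediction \cite{garban,dembin}.

Here we prove (\ref{rough}) at $T=0$, with $A(0)=1/2$, for a class of
models in which the pinning strength and the elastic constants are free
parameters. We thus obtain both the amplitude and its universality within
this class.

We rely on some known combinatorics. The ground state explores the
Voronoi cell of the lattice of cuts of a graph, a polytope described in
Refs.~\cite{bacher,amini}. The closest earlier calculation is that of de
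Jong and Shokrieh \cite{djs}, who found the second moment of the Voronoi
cell of the lattice of flows by means of spanning trees. Cuts and flows
are dual on a planar graph, which is the situation for infinite pinning
and nearest neighbor elasticity. At any finite pinning strength, however,
our graph is complete and no duality is available. We proceed instead in
two steps. In Sec.~\ref{sec:trees} we express the force correlator on an
arbitrary graph through $\Theta$-graphs, objects familiar from sandpiles
and dense polymers \cite{priezzhev,duplantier}. In Sec.~\ref{sec:large}
we show that the lack of planarity does not affect their weight at large
distance.

\subsection{Model}

We work on the periodic $L\times L$ square lattice, with $N=L^2$ sites,
and denote by $|x-y|$ the distance in the sup norm. The energy is
\begin{eqnarray}
H[u]&=&\frac12\sum_{\{x,y\}}J_{x-y}(u_x-u_y)^2\nonumber\\
&&+\frac12\sum_x g_x\min_{n\in\mathbb Z}(u_x-\alpha_x-2\pi n)^2 .
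\label{model}
\end{eqnarray}
The phases $\alpha_x$ are independent and uniform in $[0,2\pi)$, and the
overline is their average. The elastic constants $J_v=J_{-v}\ge0$,
$v\neq0$, have finite range and are positive for nearest neighbors. They
define the stiffness tensor $\kappa=\frac12\sum_vJ_v\,vv^{\rm T}$. The
pinning strengths are arbitrary numbers with
$0<g_-\le g_x\le g_+<\infty$.

The first harmonic of the potential in (\ref{model}) is the usual term
$\cos(u_x-\alpha_x)$. The correlator of the full potential is, up to
constants, $-\phi^2(1-\phi)^2$ with $\phi=u/2\pi\in[0,1]$. This is the
shape of the FRG fixed point used in Ref.~\cite{lds}.

The ground state is almost surely unique up to a global shift by a
multiple of $2\pi$. Let
$S(q)=N^{-1}\overline{|\sum_xu_xe^{iqx}|^2}$ be its structure factor and
$B(r)=N^{-1}\sum_x\overline{(u_{x+r}-u_x)^2}$. Our result is that, for
all $q\ne0$ in the Brillouin zone and $2\le|r|\le L/2$,
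\begin{eqnarray}
S(q)&=&\frac{\pi\sqrt{\det\kappa}\,\ln(1/|q|)+{\cal O}(1)}{q\cdot\kappa q},
\label{resS}\\
B(r)&=&\frac12\ln^2|r|+{\cal O}(\ln|r|).\label{resB}
\end{eqnarray}
Here and below $L$ is large, and the symbols ${\cal O}$ and the positive
constants $C,\delta,\eta$ depend only on $J$ and $g_\pm$. In particular
they do not depend on $L$. One may therefore also average over any
distribution of the $g_x$ in $[g_-,g_+]$ that is independent of the
phases.

\section{relation to spanning trees}
\label{sec:trees}

\subsection{Effective network and ground state}

Set $u=2\pi\phi$ and let $p_x\in\alpha_x/2\pi+\mathbb Z$ be the bottom of
the well occupied at site $x$. Define
$(\Delta\phi)_x=\sum_yJ_{x-y}(\phi_x-\phi_y)$, with symbol
$\hat J(q)=q\cdot\kappa q+{\cal O}(q^4)$, and $G=(g+\Delta)^{-1}$, where
$g$ is the diagonal matrix of the $g_x$. At fixed $p$ the energy is
minimal for $\phi=Ggp$. It then equals $2\pi^2\,p\cdot Qp$ with
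$Q=g-gGg$, and the pinning force is
\begin{equation}
f=g(p-\phi)=\Delta\phi=Qp .\label{force}
\end{equation}
Since $Q$ annihilates constants, it is the Laplacian of an electrical
network, with conductance $c_{xy}=g_xG_{xy}g_y>0$ between any two sites.

It is convenient to split $c_{xy}$ into parallel edges by the random walk
expansion of $G$. Each walk $(x_0,\dots,x_n)$, identified with its
reverse, becomes an edge $e$ from $x_0$ to $x_n$ with conductance
\begin{equation}
c_e=g_{x_0}g_{x_n}\frac{\prod_{k=1}^nJ_{x_k-x_{k-1}}}
{\prod_{k=0}^n(g_{x_k}+\bar J)},\qquad \bar J=\sum_vJ_v .
\label{ce}
\end{equation}
Closed walks are kept as self-loops, except those equal to their own
reverse. We give each edge a reference orientation.

The ratio $c_e/g_{x_0}$ is the probability of the walk in the following
process: at each site $x$, stop with probability $g_x/(g_x+\bar J)$, and
otherwise make a jump $v$ with probability $J_v/\bar J$. Hence the random
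walk on the network is the plain $J$-walk observed at its successive
stops.

We also draw each edge in the plane. Every jump $v$ is replaced by a fixed
monotone staircase of unit steps, the reversed staircase being used for
$-v$. Let $|e|$ be the number of unit steps in the drawing of $e$, and
$n_e(z)$ the number of its \emph{passages} through the site $z$, ends
included. We shall need the bounds
\begin{eqnarray}
&&\sum_{e}c_e\,n_e(z)\,e^{\delta|e|}\le C,\qquad \sum_aG_{za}\le C,
\label{tail}\\
&&\sum_{e:\,a\to b}c_e\,n_e(z)\le C\,G_{az}G_{zb}.\label{split}
\end{eqnarray}
To obtain them, cut the walk at one of its sites $z_1$ within the range of
$J$ from $z$. The two halves have geometrically distributed lengths, which
gives (\ref{tail}). Their total weight is at most $CG_{az_1}G_{z_1b}$.
This gives (\ref{split}), because $(g+\Delta)G=1$ implies
$G_{az_1}\le CG_{az}$.

The configuration $p$ is a ground state if and only if
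\begin{equation}
n\cdot f\le\frac12\sum_ec_e(\nabla_en)^2\quad\text{for all integer fields }n.
\label{vor}
\end{equation}
These inequalities define a fundamental domain of the lattice
$Q\mathbb Z^N$ in the hyperplane $\sum_xf_x=0$. The phases make $Qp$
uniform modulo this lattice, so $f$ is uniform in the domain (\ref{vor}).

This domain is a sum of segments \cite{bacher,amini},
\begin{equation}
{\cal P}=\Big\{\sum_ec_es_e(\delta_{e^+}-\delta_{e^-}):\ |s_e|\le\tfrac12\Big\},
\label{zono}
\end{equation}
where $e^\pm$ are the ends of $e$. Indeed ${\cal P}$ is the set of $f$
such that $v\cdot f\le\frac12\sum_ec_e|\nabla_ev|$ for all real fields
$v$. This implies (\ref{vor}), since $|k|\le k^2$ for integers.
Conversely, it follows from (\ref{vor}) by taking for $n$ the indicator of
$\{v>t\}$ and integrating over $t$.

\subsection{Force correlator and $\Theta$-graphs}

Give a subgraph the weight $w=\prod c_e$, and let $Z$ be the total weight
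of the spanning trees. We call \emph{bicycle} a connected spanning
subgraph $Y$ with $N+1$ edges, i.e.\ with two independent cycles, and we
write
\begin{equation}
\mu[\,\cdots]=Z^{-1}\sum_Yw(Y)\,(\cdots).
\end{equation}
This measure is not normalized. Once its dangling trees are removed, a
bicycle is a figure eight, a dumbbell, or a $\Theta$-graph. The latter
consists of two \emph{branch points} joined by three \emph{legs}, which
have no other vertex in common. Let $\Theta(x,y)$ be the $\mu$-measure of
the $\Theta$-graphs with branch points $x$ and $y$.

In Appendix~\ref{appA} we show that on any connected network, for
$x\neq y$,
\begin{equation}
\overline{f_xf_y}=-\frac12\Theta(x,y)
-\sum_{e:\,x\to y}c_e^2\Big(\frac14-\frac{c_eR_{xy}}6\Big),
\label{theta}
\end{equation}
where $R_{xy}$ is the effective resistance. Since $0\le c_eR_{xy}\le1$,
the last term is negative and, by (\ref{tail}), exponentially small in
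$|x-y|$.

We now use $\sum_yf_y=0$ and (\ref{force}). This yields
\begin{equation}
\frac{\hat J(q)^2S(q)}{4\pi^2}=\frac1{2N}\sum_{x\ne y}\Theta(x,y)
[1-\cos q(x-y)]+{\cal O}(q^2).
\label{Stheta}
\end{equation}
The forces are bounded by (\ref{zono}), so we also have
\begin{equation}
\sum_{y\ne x}\Theta(x,y)\le2\overline{f_x^2}\le C .\label{total}
\end{equation}
The problem is thus reduced to finding the tail of $\Theta$.

\section{large scale behavior}
\label{sec:large}

\subsection{Intersection density and general structure}

For a flow $j$ on the unit bonds, let $\bar j(z)\in\mathbb R^2$ be its
mean at the site $z$. By definition each unit step contributes half of its
vector to each of its two ends. Let $t_e(z)$ be this mean for the drawing
of $e$. For a bicycle $Y$, take the fundamental cycles $\gamma_1,\gamma_2$
of a spanning tree of $Y$ and define
\begin{equation}
\iota_z=\bar\gamma_1(z)\wedge\bar\gamma_2(z),\qquad
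\bar\gamma(z)=\sum_e\gamma(e)\,t_e(z).
\end{equation}
Another choice of the cycles changes at most the global sign of $\iota$.
This \emph{intersection density} has three properties.

(i) Let three lattice paths $\ell_1,\ell_2,\ell_3$ start inside a square
$\Sigma$, from the same site, and end with their first step out of it.
Then
\begin{equation}
\sum_{z\in\Sigma}(\bar\ell_1-\bar\ell_3)(z)\wedge(\bar\ell_2-\bar\ell_3)(z)
=\pm\frac12\label{stokes}
\end{equation}
if the three exit steps are distinct, and the sum vanishes otherwise.

To see this, note that the two flows are conserved in $\Sigma$, so that
they have stream functions $\chi=(\chi_1,\chi_2)$ on the plaquettes
touching $\Sigma$. The term $z$ of the sum is half the wedge product of
the diagonals of the quadrilateral traced by $\chi$ around $z$, i.e.\ its
signed area. The sum is then the area traced by $\chi$ around $\Sigma$.
Along this contour $\chi$ jumps only at the three exits, by $(1,0)$,
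$(0,1)$ and $(-1,-1)$ up to a common sign. It therefore traces a triangle
of area $1/2$, which degenerates if two exits coincide.

(ii) The total $\sum_z\iota_z$ is the intersection number of the two
cycles on the torus, and
\begin{equation}
\mu\Big[\Big(\sum_z\iota_z\Big)^2\Big]=\det\kappa .\label{wind}
\end{equation}

(iii) The correlator $I(z-z')=\mu[\iota_z\iota_{z'}]$ is a $2\times2$
determinant, which \emph{does not depend on the $g_x$}. At large distance
\begin{equation}
I(v)=-\frac{1}{4\pi^2(v\cdot\kappa^{-1}v)^2}
+{\cal O}\Big(\frac1{|v|^5}+\frac1{|v|^2L^2}\Big).
\label{I}
\end{equation}
Properties (ii) and (iii) are derived in Appendix~\ref{appB}.

If the drawings of different edges never met except at their ends,
$\iota_z$ would be $+1/2$ and $-1/2$ at the two branch points of a
contractible $\Theta$-graph, and zero elsewhere. One would then have
$\Theta=-4I$. In our network the legs do cross, and so do the two cycles
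of a dumbbell. We now show that this relation nevertheless survives at
large scale.

\subsection{Effect of crossings}

The determinant $\gamma_1(e_1)\gamma_2(e_2)-\gamma_1(e_2)\gamma_2(e_1)$
equals $\pm1$ if $Y-e_1-e_2$ is a spanning tree, and vanishes otherwise.
In a $\Theta$-graph the first case means that $e_1$ and $e_2$ lie on
different legs. We call \emph{contact} at $z$ a pair of passages through
$z$, by two edges $e_1,e_2$ such that $Y-e_1-e_2$ is a spanning tree.
Expanding the wedge product gives $\iota_z=\sum_\xi\iota_\xi$, where the
sum runs over the contacts $\xi$ at $z$ and $|\iota_\xi|\le1$.

Consider two contacts $\xi$ at $z$ and $\xi'$ at $z'$, with edges
$e_1,e_2$ and $e_1',e_2'$, at a large distance $d=|z-z'|$. Suppose that
the four edges are distinct. Removing them from $Y$ leaves a spanning
forest $F$ with three trees, which $e_1$ and $e_2$ connect in a chain. The
middle tree of this chain contains an end $b_1$ of $e_1$ and an end $b_2$
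of $e_2$. Let $\Gamma$ be the path made of $e_1$, the path from $b_1$ to
$b_2$ in $F$, and $e_2$. Define $\Gamma'$ in the same way from $\xi'$.

We call the pair $(\xi,\xi')$ \emph{regular} if its four edges are
distinct and the drawings of $\Gamma$ and $\Gamma'$ stay within $\sqrt d$
of $z$ and $z'$ respectively. Otherwise we call it irregular.

For a regular pair, $\Gamma$ and $\Gamma'$ are disjoint, and each tree of
$F$ contains exactly one path joining them. Hence $Y$ is a $\Theta$-graph
with branch points $x\in\Gamma$ and $y\in\Gamma'$. Moreover $\Gamma$
consists of the initial parts of two legs issued from $x$, and likewise
for $\Gamma'$ and $y$.

Let ${\cal N}(z,z')$ be the $\mu$-integral of the number of pairs of
contacts at $(z,z')$, and ${\cal N}_{\rm irr}(z,z')$ the same for
irregular pairs. We prove in Appendix~\ref{appC} that, for some
$0<\eta\le1/2$ and all large $d$,
\begin{eqnarray}
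{\cal N}(z,z')&\le&C\,\Theta(z,z')+Cd^{-10},\label{Nall}\\
{\cal N}_{\rm irr}(z,z')&\le&Cd^{-\eta}\,\Theta(z,z')+Cd^{-10}.
\label{Nirr}
\end{eqnarray}
The reason is that two contacts can be rewired into two branch points at
a bounded cost. If the pair was irregular, this leaves a long dangling
branch that starts next to a leg, which is unlikely.

These bounds allow us to compare $\Theta$ with $I$. Define
\begin{equation}
\Theta_>(r)=\frac1N\sum_{|x-y|\ge r}\Theta(x,y).
\end{equation}
Let $r$ be large, and let $\Phi(v)$ be a function with $|\Phi|\le C$ that
vanishes for $|v|<r$. Assume also that
$|\Phi(v)-\Phi(v')|\le C|v-v'|/|v|$ whenever $|v-v'|\le|v|/2$. We claim
that
\begin{eqnarray}
&&\Big|\frac1N\sum_{x,y}\Phi(x-y)\,[\Theta(x,y)+4I(x-y)]\Big|\nonumber\\
&&\qquad\le C\big[r^{-\eta}\,\Theta_>(r/4)+r^{-8}+L^{-2}\big].
\label{compare}
\end{eqnarray}

To prove this, take a $\Theta$-graph with branch points at a large
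distance $D=|x-y|$. Let $\Sigma_x$ be the square of radius
$\lceil4\sqrt D\rceil$ centered at $x$. We say that a contact is
\emph{attached} to $x$ if both of its passages occur before their legs,
followed from $x$, first leave $\Sigma_x$. It is \emph{strictly} attached
if in addition it is not on the boundary of $\Sigma_x$. The same
definitions apply to $y$. By the description above, the two contacts of a
regular pair are strictly attached, one to each branch point, and
$|D-d|\le2\sqrt d$.

Let $m_x$ be the sum of $\iota_\xi$ over the contacts attached to $x$. We
may take for $\gamma_1,\gamma_2$ the differences between the first two
legs and the third. Then (\ref{stokes}) gives $m_x\in\{0,\pm\frac12\}$.
The value $0$ requires a contact on the boundary of $\Sigma_x$.

We start from
\begin{equation}
\sum_{z,z'}\Phi(z-z')I(z-z')
=\mu\Big[\sum_{\xi,\xi'}\iota_\xi\iota_{\xi'}\Phi(z-z')\Big].
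\label{pairs}
\end{equation}
On the right we keep only the pairs for which $Y$ is a $\Theta$-graph with
$D\ge r/2$, and $\xi,\xi'$ are attached to different branch points $x,y$.
The discarded pairs with $\Phi\neq0$ are irregular and have $d\ge r$, so
they are controlled by (\ref{Nirr}). In the pairs that are kept we replace
$\Phi(z-z')$ by $\Phi(x-y)$. These pairs have $d\ge r/4$, and each one
causes an error ${\cal O}(r^{-1/2})$, which is controlled by (\ref{Nall}).
Up to $N$ times the right-hand side of (\ref{compare}), the sum
(\ref{pairs}) is therefore equal to
\begin{equation}
\mu\Big[\sum_{(x,y)}m_xm_y\,\Phi(x-y)\Big],
\label{mm}
\end{equation}
where $(x,y)$ runs over the two orderings of the branch points of a
$\Theta$-graph.

Suppose that all contacts are strictly attached and that
$\sum_z\iota_z=0$. Then $m_x=-m_y=\pm\frac12$, so $m_xm_y=-\frac14$. Since
$|m_xm_y|\le\frac14$ in all cases, it remains to bound the measure of the
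exceptions with $D\ge r$.

Those with $\sum_z\iota_z\ne0$ have measure at most $\det\kappa$, by
(\ref{wind}). In the others, some contact $\xi$ is not strictly attached.
One of the branch points is at distance at least $r/2$ from $\xi$, and
two legs form a contact $\xi'$ at this point. The pair $(\xi,\xi')$ is
irregular, so (\ref{Nirr}) applies again. We may thus replace $m_xm_y$ by
$-\frac14$ in (\ref{mm}), which proves (\ref{compare}).

\subsection{Calculation of the amplitude}

We first apply (\ref{compare}) to the ramp
$\Phi_r(v)=\min(1,\max(0,|v|/r-1))$. Since $|I(v)|\le C|v|^{-4}$ by
(\ref{I}), we get, for large $r\le L/4$,
\begin{equation}
\Theta_>(2r)\le Cr^{-2}+Cr^{-\eta}\,\Theta_>(r/4).
\end{equation}
We iterate this inequality, starting from (\ref{total}) at a scale where
$Cr^{-\eta}<1/128$. The result is
\begin{equation}
\Theta_>(r)\le Cr^{-2}.\label{apriori}
\end{equation}

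Now let $q$ be small. By (\ref{apriori}), the distances beyond a fixed
fraction of $1/|q|$ contribute ${\cal O}(q^2)$ to (\ref{Stheta}). At
shorter distances $v$, replacing $1-\cos qv$ by $\frac12(q\cdot v)^2$ also
costs ${\cal O}(q^2)$.

We split the remaining sum with the functions $\Phi_r-\Phi_{2r}$, for
dyadic $r\le1/(4|q|)$. To each piece we apply (\ref{compare}) with
\begin{equation}
\Phi(v)=\frac{(q\cdot v)^2}{q^2r^2}\,[\Phi_r(v)-\Phi_{2r}(v)].
\end{equation}
By (\ref{apriori}), replacing $\Theta$ by $-4I$ at scale $r$ costs at most
$Cq^2(r^{-\eta}+r^2/L^2)$. These errors add up to ${\cal O}(q^2)$. Hence
\begin{eqnarray}
\frac{\hat J(q)^2S(q)}{4\pi^2}
&=&\frac1{4\pi^2}\sum_{1\le|v|\le1/|q|}
\frac{(q\cdot v)^2}{(v\cdot\kappa^{-1}v)^2}+{\cal O}(q^2)\nonumber\\
&=&\frac{\sqrt{\det\kappa}}{4\pi}\,(q\cdot\kappa q)\ln\frac1{|q|}
+{\cal O}(q^2),\quad
\end{eqnarray}
where the last step uses the variable $\kappa^{-1/2}v$. This is
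(\ref{resS}). For $q$ of order one, (\ref{resS}) only states that $S$ is
bounded, which follows from (\ref{force}).

Finally, $B(r)=\frac2N\sum_{q\ne0}S(q)(1-\cos qr)$. The modes with
$|q|<1/|r|$ contribute ${\cal O}(\ln|r|)$, and so does the ${\cal O}(1)$
term of (\ref{resS}). For the other modes, a summation by parts shows that
the cosine also contributes ${\cal O}(\ln|r|)$. To the same accuracy the
sum may be replaced by an integral, and
\begin{equation}
B(r)=2\int_{1/|r|}^{1}\frac{d^2q}{(2\pi)^2}
\frac{\pi\sqrt{\det\kappa}\,\ln(1/|q|)}{q\cdot\kappa q}
+{\cal O}(\ln|r|).
\end{equation}
The angular integral of $q^2/(q\cdot\kappa q)$ is
$2\pi/\sqrt{\det\kappa}$. The stiffness thus drops out, and we obtain
(\ref{resB}).

\subsection{Extension to random forces, infinite pinning and films}

The CO model usually includes a term $-h\cdot\nabla u$, with $h$ an
independent white noise. It is removed by a shift of $u$, which leaves the
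phases independent and uniform. The shift adds ${\cal O}(q^{-2})$ to
$S(q)$, so (\ref{resS}) and (\ref{resB}) are unchanged.

The case $g_x=\infty$ is the solid-on-solid model on a random substrate.
The edges are then the bonds themselves, with $c_e=J_e$. Assume that,
whenever $J_v>0$, $J$ is positive at all nonzero points of the rectangle
with opposite corners $0$ and $v$. Then (\ref{tail}) and (\ref{split})
hold with $G_{ab}$ replaced by $\delta_{ab}+J_{a-b}$, and the proof goes
through as written. This includes the model simulated in
Refs.~\cite{rieger,schwarz}.

Consider now a film of $k$ layers, each described by (\ref{model}) with
the same $J$ and independent phases, coupled by vertical springs.
Sec.~\ref{sec:trees} holds on any graph. In Sec.~\ref{sec:large} we
project the drawings onto the plane, counting vertical steps in $|e|$, and
we sum $\Theta$ over the two columns. In (\ref{split}) and
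Appendix~\ref{appC} we take for $z,z'$ any sites of these columns. The
one-forms of Appendix~\ref{appB} are the same in all layers, so the only
change in (\ref{I}) is $\kappa\to k\kappa$.

The total force on a column is $k\Delta\bar\phi$, where $\bar\phi$ is the
mean over the layers. The factors $k^2$ cancel in (\ref{Stheta}), so
$2\pi\bar\phi$ obeys (\ref{resS}) and (\ref{resB}). The difference
$\phi-\bar\phi$ is bounded, because the forces are bounded and the
transverse modes are massive. Hence (\ref{resB}) holds in each layer, with
constants that now depend on the film.

\section{conclusion}

We have shown that the ground state of the model (\ref{model}) is
super-rough with $A(0)=1/2$, whatever the pinning strength, the elastic
constants and the thickness. The pinning strengths drop out because the
intersection correlator $I$ does not depend on them, and because crossings
alter the relation $\Theta=-4I$ only by terms that are summable over
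scales.

This confirms the conclusion of Ref.~\cite{lds} that $A(0)>0$, and
excludes the free fermion value for these models. The exact amplitude lies
between the two FRG estimates, and within the range of the numerical
ones. It also equals the value at $\tau=1$ of the formula
$2\tau^2(1-\tau/2)^2$, which was proposed in Ref.~\cite{perret} as a
guess for resumming the two-loop result.

Two questions are not settled here. Our proof uses parabolic wells in an
essential way, and for a pure cosine the same amplitude is only expected,
by universality. The proof is also restricted to $T=0$, since at positive
temperature the forces are no longer uniform in a polytope.

\appendix

\section{calculation of the force correlator}
\label{appA}

Fix $x\ne y$. We give the hyperplane $\sum f=0$ the Lebesgue measure in
all coordinates but one. For a network ${\cal G}$, let $\nu_{\cal G}$ be
the image under $f\mapsto(f_x,f_y)$ of this measure restricted to
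${\cal P}$. It vanishes if ${\cal G}$ is disconnected. Self-loops play no
role, and parallel edges can be merged, so the recursion below is finite.

Take an edge $e$ that touches neither $x$ nor $y$. Adding its segment in
(\ref{zono}) lengthens by $c_e$ every chord of the polytope of
${\cal G}-e$ parallel to $\delta_{e^+}-\delta_{e^-}$. These chords are
labeled by the polytope of the contracted network ${\cal G}/e$, and
$f_x,f_y$ are constant along them. Therefore
\begin{equation}
\nu_{\cal G}=\nu_{{\cal G}-e}+c_e\,\nu_{{\cal G}/e}.
\end{equation}
This is the classical recursion for the volume of a sum of segments
\cite{shephard}, and it shows that the total mass is $Z$. Iterating it
gives
\begin{equation}
\nu_{\cal G}=\sum_Fw(F)\,\nu_F .\label{minors}
\end{equation}
Here $F$ runs over the spanning forests of ${\cal G}$ with $x$ and $y$
removed. The measure $\nu_F$ refers to the network in which each tree $i$
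of $F$ is contracted to a point. This point is joined only to $x$ and $y$,
by total conductances $a_i$ and $b_i$.

We now compute $\nu_F$. The force $f_i$ satisfies
$|f_i|\le(a_i+b_i)/2$. At fixed $f_i$, the contribution of tree $i$ to
$f_x$ ranges over an interval of length
\begin{equation}
\lambda_i=\min\big(a_i,\ b_i,\ \tfrac12(a_i+b_i)-|f_i|\big)
\end{equation}
and center $\sigma_i$. Its contribution to $f_y$ ranges over an interval
of the same length and center $\sigma_i'$. The centers are odd in $f_i$,
and $\sigma_i\sigma_i'=\frac14(a_i-\lambda_i)(b_i-\lambda_i)$.

Let $\langle\cdots\rangle$ denote here the average over independent
uniform $f_i$. For $a\le b$ and any function $\psi$ one has
$(a+b)\langle\psi(\lambda)\rangle=(b-a)\psi(a)+2\int_0^a\psi$. This gives
\begin{equation}
\langle\lambda\rangle=\frac{ab}{a+b},\quad
\langle\sigma\sigma'\rangle=\frac{\langle\lambda^2\rangle}4,\quad
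\langle\lambda\sigma\sigma'\rangle=\frac{\langle\lambda^3\rangle}{12}.
\label{moments}
\end{equation}

We treat each direct edge $e$ from $x$ to $y$ as an additional index, with
$\lambda=c_e$ and $\sigma=\sigma'=0$, and we set
$\Lambda=\sum_k\lambda_k$. At fixed $f_i$ one has
$f_x=\sum\sigma_i+\zeta$ and $f_y=\sum\sigma_i'-\zeta$, with
$|\zeta|\le\Lambda/2$. With $K_F=\prod_i(a_i+b_i)$, the mass of $\nu_F$ is
thus $K_F\langle\Lambda\rangle$. By parity,
\begin{equation}
\int f_xf_y\,d\nu_F
=K_F\Big\langle\Lambda\sum_i\sigma_i\sigma_i'-\frac{\Lambda^3}{12}\Big\rangle .
\end{equation}
We expand $\Lambda^3$ and use (\ref{moments}). All the terms in which a
tree index is repeated cancel, and the average reduces to
\begin{equation}
-\frac12\sum_{k<l<m}\langle\lambda_k\rangle\langle\lambda_l\rangle
\langle\lambda_m\rangle
-\sum_e\Big(\frac{c_e^2\langle\Lambda\rangle}4-\frac{c_e^3}6\Big).
\label{e3}
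\end{equation}

Multiplied by $K_F$, the first sum counts the ways of choosing three
connections from $x$ to $y$, and of attaching each remaining tree by one
edge. A connection is either a direct edge or a tree joined to both $x$
and $y$. After summation over $F$ this gives $Z\,\Theta(x,y)$. We also
have $\sum_Fw(F)K_F\langle\Lambda\rangle=Z$. Lastly, $\sum_Fw(F)K_F$ is
the tree sum with $x$ and $y$ identified, which is $ZR_{xy}$ by
Kirchhoff's formula. Inserting (\ref{e3}) into (\ref{minors}) and dividing
by $Z$ gives (\ref{theta}).

\section{calculation of the determinant}
\label{appB}

For a one-form $\theta$ on the edges, let
$\Pi(\theta,\theta)=\min_v\sum_ec_e(\theta_e-\nabla_ev)^2$, and extend
$\Pi$ by bilinearity. For two pairs of one-forms one has
\begin{equation}
\mu\big[\det\theta^i(\gamma_j)\,\det\theta'^i(\gamma_j)\big]
=\det\Pi(\theta^i,\theta'^j),\label{gram}
\end{equation}
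where $\theta(\gamma)$ is the circulation along $\gamma$. This is a known
form of the matrix-tree theorem \cite{lyons,kassel,pss}, and we recall its
proof.

Form the matrix whose columns are the gradients of $\delta_x$, for all
sites but one, followed by $\theta^1,\theta^2$. Form the same matrix with
$\theta'$, and take the determinant of their product weighted by the
$c_e$. By Schur's formula and the matrix-tree theorem, it equals
$Z\det\Pi$. By the Cauchy-Binet formula, it is a sum over sets of $N+1$
edges. Only bicycles contribute, and their minors are
$\det\theta^i(\gamma_j)$ and $\det\theta'^i(\gamma_j)$ up to a common
sign. This proves (\ref{gram}).

All the forms that we need are obtained by summing, along the walk $e$, a
form $\theta$ defined on the bonds of $J$. For such forms, $\Pi$ is the
same on the network as on the bare lattice with conductances $J$. Indeed,
after subtracting a gradient we may assume that
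$\sum_yJ_{x-y}\theta_{xy}=0$. The sum of $\theta$ along the stopped walk
is then a martingale. Its mean vanishes, so $\theta$ is divergence free on
the network as well. Its variance gives
\begin{equation}
\sum_ec_e\theta_e^2=\frac12\sum_{a,x,y}g_aG_{ax}J_{x-y}\theta_{xy}^2
=\frac12\sum_{x,y}J_{x-y}\theta_{xy}^2,
\end{equation}
where we used $\sum_ag_aG_{ax}=1$.

To obtain (\ref{I}), we apply (\ref{gram}) to the two components of
$t_e(z)$ and of $t_e(z')$. On the bare lattice these forms have bounded
support. Their divergences $\varrho^i$ are neutral, with dipole moments
$\kappa^{ij}$, because $\sum_zt_e(z)$ is the vector of the bond $e$. For
large $v=z-z'$,
\begin{equation}
\Pi^{ij}(v)=-\frac1N\sum_{q\ne0}e^{iqv}\,
\frac{\hat\varrho^i(q)^*\hat\varrho^j(q)}{\hat J(q)} .
\end{equation}
The fraction is smooth away from $q=0$. It equals
$(\kappa q)^i(\kappa q)^j/(q\cdot\kappa q)$ plus a remainder whose $n$-th
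derivatives are ${\cal O}(|q|^{1-n})$.

Replacing the sum by an integral costs ${\cal O}(L^{-2})$. This is seen by
cutting off smoothly the modes with $|q|\lesssim1/L$ and applying Poisson
summation to the others. Hence
\begin{eqnarray}
\Pi(v)&=&\kappa\,[\partial\partial G_0(v)]\,\kappa
+{\cal O}(|v|^{-3}+L^{-2}),\\
G_0(v)&=&-\frac{\ln(v\cdot\kappa^{-1}v)}{4\pi\sqrt{\det\kappa}} .
\end{eqnarray}
In the variable $\tilde v=\kappa^{-1/2}v$, the Hessian of $\ln|\tilde v|$
has eigenvalues $\pm1/\tilde v^2$. Taking the determinant gives (\ref{I}).

To obtain (\ref{wind}), note that for $q\ne0$ the Fourier component of
$\bar j$, for a conserved flow $j$, is a multiple of the real vector
$(\cos\frac{q_1}2\sin\frac{q_2}2,\,-\cos\frac{q_2}2\sin\frac{q_1}2)$.
Only $q=0$ thus contributes to $\sum_z\iota_z$, which is therefore the
wedge product of the winding vectors of $\gamma_1$ and $\gamma_2$. These
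vectors are the circulations of the displacement divided by $L$. For this
pair of forms $\Pi=\kappa$, and (\ref{gram}) gives (\ref{wind}).

\section{bounds on crossings}
\label{appC}

We prove (\ref{Nall}) and (\ref{Nirr}). Set $\rho=\sqrt d$ and
$s=\ln^2d$. We call an edge \emph{long} if $|e|>s$ and its drawing comes
within $\rho$ of $z$ or $z'$.

\subsection{Long edges}

In a spanning tree drawn with probability $w/Z$, the edges form a
determinantal process with a symmetric positive kernel \cite{burton}. By
Hadamard's inequality, given distinct edges are all present with
probability at most $\prod c_eR_{e^+e^-}$. Since the nearest neighbor
conductances are bounded below, $R_{e^+e^-}\le C|e|$.

For a contact $\xi$, the graph $Y-e_1-e_2$ is a spanning tree. The measure
of the $Y$ that have this contact and contain some other prescribed edges
is thus at most $c_{e_1}c_{e_2}\prod Cc_e|e|$. We sum over the passages
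that define $\xi$ and $\xi'$, and over one long edge, which may be one of
the four edges. By (\ref{tail}), the bicycles with a long edge contribute
at most $C\rho^2e^{-\delta s/2}\le Cd^{-10}$ to ${\cal N}$.

From now on we assume that $Y$ has no long edge. The four edges are then
distinct, and their ends lie within $s$ of $z$ or $z'$.

\subsection{Rewiring}

Define
\begin{equation}
W=\frac1Z\sum_{a,a'}\ \prod_{i=1}^3G_{za_i}G_{z'a_i'}\sum_Fw(F).
\label{W}
\end{equation}
Here the $a_i$ lie within $s$ of $z$ and the $a_i'$ within $s$ of $z'$.
The last sum runs over the spanning forests with three trees
$F_1,F_2,F_3$ such that $a_i,a_i'\in F_i$.

Write $Y$ as $F$ plus the four edges, and sum over these edges at fixed
ends using (\ref{split}). This gives one factor $G$ for each of the eight
ends. Among the four ends near $z$ we can choose one in each tree of $F$,
and likewise near $z'$. The two remaining ends are summed using
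(\ref{tail}). The pairs without long edges therefore contribute at most
$CW$ to ${\cal N}$.

Next we show that $W\le C\,\Theta(z,z')$. In a term of (\ref{W}), suppose
that $z\in F_j$ and $z'\in F_k$. The sums over $a_j$ and $a_k'$ give a
constant. For $i\ne j$ we use $G_{za_i}\le Cc_{za_i}$, and read this
factor as the weight of a new edge from $z$ to $a_i$. For $i\ne k$ we add
in the same way an edge from $z'$ to $a_i'$.

The result is a bicycle with three paths from $z$ to $z'$, one through
each $F_i$. It is thus a $\Theta$-graph with branch points $z$ and $z'$.
It arises at most $3!\times3\times3$ times, since the new edges are two of
the three leg edges at $z$ and two of the three at $z'$. This proves
(\ref{Nall}).

\subsection{Irregular pairs}

Take an irregular pair without long edges. By symmetry we may assume that
it is the drawing of $\Gamma$ that goes farther than $\rho$. The path from
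$b_1$ to $b_2$ in $F$ then has a vertex at distance at least $\rho/2$ from
$z$.

Label the middle tree $F_2$, and choose the $a_i'$ as above. The paths
from $b_1$ and $b_2$ to $a_2'$ merge at some vertex. Before or at this
vertex, one of them reaches distance $\rho/2$, say the path from $b_2$. We
then choose $a_2=b_1$.

Let $P_i$ be the path from $a_i$ to $a_i'$ in $F_i$. With our choice, the
branch of $F$ that joins $b_2$ to $P=P_1\cup P_2\cup P_3$ reaches distance
$\rho/2$ from $z$. Given $P$, the rest of $F$ is a weighted spanning
forest rooted on $P$. By Wilson's theorem \cite{wilson}, the branch from
$b_2$ is distributed as the loop erasure of the network walk from $b_2$,
run until it hits $P$.

It is therefore enough to prove the following estimate, uniformly in $b_2$
within $s$ of $z$ and in $P_1$ without long edges: the $J$-walk from $b_2$
reaches distance $\rho/2$ before making a stop on $P_1$ with probability
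at most $Cd^{-\eta}$. Summing as before then bounds the irregular pairs by
$Cd^{-\eta}W$, which gives (\ref{Nirr}).

This is a weak form of the Beurling estimate \cite{lawler}. We give the
argument, because our path has gaps. The path $P_1$ starts within $s$ of
$z$ and leaves the ball of radius $\rho$ by jumps of at most $s$. For
$s^2\le t\le\rho/2$, it therefore contains $n\asymp t/s$ vertices $k_j$
with $2js\le|k_j-z|\le(2j+1)s\le t$. They satisfy $|k_i-k_j|\ge s|i-j|$,
and $n\ge\ln t$.

Run the $J$-walk for $t^2$ steps, from any point within $t$ of $z$. By the
local central limit theorem, the mean number of visits to the $k_j$ is at
least $n/C$. For a walk started from one of the $k_j$, this mean is at
most
\begin{equation}
C\Big(\ln t+\sum_{j=1}^n\ln\frac{4t}{sj}\Big)\le C'n .
\end{equation}
By the Markov property, the walk hits these vertices with a probability
bounded below independently of $t$. On hitting one, it stops with
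probability at least $g_-/(g_-+\bar J)$.

By Kolmogorov's inequality, the probability that the walk moves farther
than $Mt$ within $t^2$ steps is at most $C/M^2$. For a large fixed $M$,
the walk thus stops on $P_1$ before reaching distance $(M+1)t$ from $z$
with a probability bounded below. We repeat this argument on a geometric
sequence of scales $t$ between $s^2$ and $\rho/2$. The number of such
scales is of order $\ln d$, so the probability of never stopping on $P_1$
is at most $Cd^{-\eta}$.

\end{document}
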